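# Identification of Measurable Nonlinearity in a Half-Hölder Conductivity Equation via the Local Dirichlet-to-Neumann Map

Claude

*Autonomous unpublished manuscript*

**Abstract**

For a quasilinear elliptic equation of divergence type in dimension $n\ge3$, we show that real measurements on an arbitrary open part of the boundary determine the linear term and every Taylor coefficient of the nonlinearity. The linear term is only Hölder continuous of exponent $1/2$. The nonlinear coefficients are anisotropic and only bounded and measurable. The proof uses a Carleman estimate for functions with values in a Gaussian space of harmonic functions.

## 1 Introduction

Let $\Omega\subset\mathbf R^n$, $n\ge3$, be a bounded connected open set of class $C^2$, and let $\Gamma$ be a nonempty open subset of $\partial\Omega$. We study the Dirichlet problem

$$\nabla\cdot C(x,\nabla u)=0\ \text{ in }\Omega,\qquad u|_{\partial\Omega}=f,\tag{1.1}$$

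for a real law, measurable in $x$, which has an expansion of some order $m\ge2$:

$$C(x,q)=\gamma(x)q+\sum_{k=2}^mP_k(x,q)+R(x,q),\qquad q\in\mathbf R^n.\tag{1.2}$$

Here $\gamma\in C^{0,1/2}(\overline\Omega)$ is positive. Each $P_k$ is an $\mathbf R^n$-valued homogeneous polynomial of degree $k$ in $q$ with coefficients in $L^\infty(\Omega)$. The remainder is $o(|q|^m)$ as $q\to0$, uniformly in $x$. We also assume that, for some $c>0$,

$$|C(x,q)-C(x,q')|\le c^{-1}|q-q'|,\qquad (C(x,q)-C(x,q'))\cdot(q-q')\ge c|q-q'|^2.\tag{1.3}$$

The laws of Kang and Nakamura [10] are given only for small $q$. Cutting off their nonlinear part near $q=0$ gives (1.3) without changing the small solutions.

By the Browder–Minty theorem, (1.1) has a unique solution $u\in H^1(\Omega)$. The local Dirichlet-to-Neumann (DN) map is defined for real $f,g\in C_c^2(\Gamma)$ by

$$\langle\Lambda_C(f),g\rangle=\int_\Omega C(x,\nabla u)\cdot\nabla v\,dx,\qquad v\in H^1(\Omega),\quad v|_{\partial\Omega}=g.$$

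Our main result is the following.

**Theorem 1.1** *Let $C^{(1)},C^{(2)}$ be as above. Suppose that for all real $f,g\in C_c^2(\Gamma)$*

$$\langle\Lambda_{C^{(1)}}(tf)-\Lambda_{C^{(2)}}(tf),g\rangle=o(t^m),\qquad t\downarrow0.\tag{1.4}$$

*Then $\gamma_1=\gamma_2$, and $P^{(1)}_k(x,\cdot)=P^{(2)}_k(x,\cdot)$ for almost every $x\in\Omega$ and $2\le k\le m$.*

The converse holds by Lemma 2.1. The main theorem of [10] concerns $m=2$, $\gamma\in C^2$, nonlinear coefficients in $C^1$, and complex data on the whole boundary.

The nonlinear terms are identified through a completeness theorem.

**Theorem 1.2** *Let $\gamma\in C^{0,1/2}(\overline\Omega)$ be positive. Let $S$ be a bounded measurable field of real trilinear forms, symmetric in the first two arguments. If*

$$\int_\Omega S(\nabla u,\nabla w,\nabla v)\,dx=0$$

*for all solutions $u,w,v$ of $\nabla\cdot\gamma\nabla u=0$ with boundary values in $C^2_c(\Gamma)$, then $S=0$ almost everywhere.*

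Both theorems come from one local statement. We write $L_j=\nabla\cdot\gamma_j\nabla$.

**Theorem 1.3** *Let $\widetilde\Omega\subset\mathbf R^n$ be bounded and open, let $\gamma_1,\gamma_2$ be positive and $C^{0,1/2}$ on its closure, and let $G_j$ be the inverse of $L_j:H_0^1(\widetilde\Omega)\to H^{-1}(\widetilde\Omega)$. Let $D\Subset\widetilde\Omega$ be a ball and $y_0\in\partial D$. There is a ball $V\ni y_0$ with the following property. If a matrix field $A\in L^\infty(\widetilde\Omega)$ vanishes in $D$ and*

$$\int A\nabla G_1g\cdot\nabla G_2h\,dx=0\qquad\text{for all }g,h\in C_c^\infty(D),\tag{1.5}$$

*then there is a continuous vector field $b$ on $V$, vanishing in $V\cap D$, such that $b\cdot\nabla u\in H^1_{\rm loc}(V)$ and*

$$L_2(b\cdot\nabla u)=\nabla\cdot(A\nabla u)\qquad\text{whenever }L_1u=0\text{ in }V.\tag{1.6}$$

*If $A$ is a scalar function, one can take $b=0$.*

The exponent $1/2$ is the endpoint of Liu's unique continuation theorem [12], and it cannot be lowered to any exponent at which unique continuation fails. Indeed, suppose that $w\in C^1(\overline\Omega)$ is a nonzero solution vanishing near $\Gamma$. For small $a$, the substitution $u\mapsto u/(1+aw)$ shows that $\gamma$ and $(1+aw)^2\gamma$ have the same local DN map, as in [6]. We do not construct such a $w$ here, and we make no claim about the remainder $R$.

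The closest earlier work is that of Lin [11]. For a smooth, possibly anisotropic, linear term, he proved Theorem 1.2 for $S\in L^2$ and determined smooth nonlinearities near $q=0$ from local data, up to the natural gauge. His proof rests on the solution of the smooth local Calderón problem [13, 16] and differentiates the solutions several times. Before that, Cârstea and Feizmohammadi [4] recovered all Taylor coefficients from full data when $\gamma=1$.

For the linear equation, local data determine $C^{1,1}$ conductivities by [16]; see also [8]. With full data, uniqueness is known for Lipschitz conductivities [3], for bounded $W^{1,2}$ conductivities [5], and for Hölder exponents above $0.8146\ldots$ when $n=3$ [12]. These results do not cover our $\gamma$, so we identify it along the way.

Our plan is to continue an operator acting on solutions until it becomes local. This is inspired by the continuation of mixed Green kernels in [13, 16]. The inversion and the passage from local to global follow [7]. Smoothing the coefficient at the scale of the Carleman parameter is the device used in [12]. The identity behind our vector-valued estimate is of Pestov type; compare [14].

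Section 2 expands the DN map. Section 3 deduces Theorems 1.1 and 1.2 from Theorem 1.3, which is proved in Section 4. The Appendix proves three weighted estimates.

## 2 Asymptotics of DN map

Throughout, $\|\cdot\|$ is an $L^2$ norm and $B_R=B(0,R)$.

Let $u_1$ and $v$ solve the linear equation with boundary values $f$ and $g$. For $2\le k\le m$, let $F_k$ be the coefficient of $t^k$ in $\sum_lP_l(x,\sum_{j<k}t^j\nabla u_j)$, and define $u_k$ by

$$\nabla\cdot(\gamma\nabla u_k+F_k)=0,\qquad u_k|_{\partial\Omega}=0.$$

Since $\gamma$ is continuous, $u_k\in W^{1,p}(\Omega)$ for every $p<\infty$. Note that $F_k-P_k(x,\nabla u_1)$ depends only on $f,\gamma,P_2,\dots,P_{k-1}$.

**Lemma 2.1** *As $t\downarrow0$,*

$$\langle\Lambda_C(tf),g\rangle=t\int_\Omega\gamma\nabla u_1\cdot\nabla v+\sum_{k=2}^mt^k\int_\Omega F_k\cdot\nabla v+o(t^m).$$

*Proof.* Put $u^t=\sum_{k\le m}t^ku_k$. We have $|R|\le C|q|^m$ for all $q$, so dominated convergence gives

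$$C(x,\nabla u^t)=t\gamma\nabla u_1+\sum_{k=2}^mt^k(\gamma\nabla u_k+F_k)+o(t^m)\quad\text{in }L^2.$$

The explicit terms are divergence free. By monotonicity, the exact solution differs from $u^t$ by $o(t^m)$ in $H^1$. By the Lipschitz bound, its flux has the same expansion. Finally $\int\gamma\nabla u_k\cdot\nabla v=0$ for $k\ge2$. $\square$

## 3 Proof of Theorems 1.1 and 1.2

Push a compact part of $\Gamma$ outward to obtain a $C^2$ domain $\widetilde\Omega\supset\Omega$, and fix a ball $D_0\Subset\widetilde\Omega\setminus\overline\Omega$. Extend $\gamma$ as a positive $C^{0,1/2}$ function, with Dirichlet inverse $G$, and put $\mathcal G=\{Gg:g\in C_c^\infty(D_0)\}$. By the Schauder estimates, elements of $\mathcal G$ are limits in $C^1(\overline\Omega)$ of solutions with data in $C_c^2(\Gamma)$.

A solution in a connected open set which vanishes on a ball vanishes identically; see [12, Theorem 1.2] or (4.4) below. The Runge property follows by the usual duality argument: a solution in a ball $V\Subset\widetilde\Omega\setminus\overline{D_0}$ is a limit in $C^1_{\rm loc}(V)$ of elements of $\mathcal G$. Hence, for $y\in\widetilde\Omega\setminus\overline{D_0}$ and any entire harmonic function $h$, there are $u_\ell$ in the complex span of $\mathcal G$ with

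$$(\nabla u_\ell)(y+\ell z)\to\nabla h(z)\quad\text{uniformly for }|z|\le1,\text{ as }\ell\to0.\tag{3.1}$$

Indeed, approximate the solution in $B(y,2\ell)$ with boundary value $\ell h((x-y)/\ell)$. In particular, near $y$ the gradients of some $n$ elements of $\mathcal G$ form a frame.

Suppose that (1.5) holds with $D_0$ in place of $D$, and that $A=0$ in a connected open set $E\supset\overline{D_0}$. For $g\in C_c^\infty(D_0)$, the function $G_2\nabla\cdot(A\nabla G_1g)$ vanishes in $D_0$, hence in $E$. Repeating this with $g$ and $h$ exchanged gives (1.5) for all $g,h\in C_c^\infty(E)$. If $E\ne\widetilde\Omega$, there is a ball $D\subset E$ with $D\Subset\widetilde\Omega$ and a point $y_0\in\partial D\cap\partial E$. Theorem 1.3 applies there.

*Identification of $\gamma$.* By Lemma 2.1 the linear local DN maps agree. They determine a continuous scalar conductivity on $\Gamma$ [1]. We may therefore extend $\gamma_1,\gamma_2$ so that they agree outside $\Omega$. Green's formula gives (1.5) on $D_0$ for $A=\gamma_1-\gamma_2$.

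Let $E$ be the component containing $D_0$ of the interior of $\{A=0\}$, and suppose $E\neq\widetilde\Omega$. Put $a=\gamma_2/\gamma_1$ and $I=\gamma_1\nabla u$, where $L_1u=0$. Theorem 1.3 gives $\nabla\cdot I=\nabla\cdot(aI)=0$ near $y_0$. For a mollifier $\theta_\ell$ it follows that

$$I(y)\cdot\nabla(\theta_\ell*a)(y)=-\int(a(x)-a(y))(I(x)-I(y))\cdot\nabla\theta_\ell(y-x)\,dx=O(1).$$

Using a frame of such fields $I$, we see first that $a$ is Lipschitz near $y_0$, and then that $\nabla a=0$. Thus $a=1$ near $y_0$, contrary to $y_0\in\partial E$. Hence $\gamma_1=\gamma_2$.

*Proof of Theorem 1.2.* Extend $S$ by zero. Let $E$ be the component containing $D_0$ of the largest open set where $S=0$ almost everywhere, and suppose $E\ne\widetilde\Omega$.

For $u,w\in\mathcal G$, apply Theorem 1.3 to $S(\cdot,\nabla w,\cdot)$ and to $S(\nabla u,\cdot,\cdot)$. We obtain vector fields $b_w$ and $b'_u$ on a fixed ball $V$. The functions $b_w\cdot\nabla u$ and $b'_u\cdot\nabla w$ solve the same equation and vanish in $V\cap D$, so they are equal. Letting $\nabla u$ run through a frame, we get $b_w=\beta\nabla w$ near $y_0$, with a continuous matrix $\beta$ independent of $w$. Therefore

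$$\nabla\cdot\gamma\nabla(\nabla u\cdot\beta\nabla w)=\nabla\cdot S(\nabla u,\nabla w,\cdot).\tag{3.2}$$

Use (3.1) with $e^{\zeta\cdot z}$ and $e^{\xi\cdot z}$, where $\zeta\cdot\zeta=\xi\cdot\xi=0$. After rescaling, the right side of (3.2) is the divergence of a field of size $O(\ell)$. By Caccioppoli's inequality we can pass to the limit, and $(\zeta\cdot\beta(y)\xi)e^{(\zeta+\xi)\cdot z}$ is harmonic. Thus

$$(\zeta\cdot\xi)(\zeta\cdot\beta(y)\xi)=0.$$

For $n\ge3$ the null cone is irreducible and spans $\mathbf C^n$, so $\beta=0$.

Now the right side of (3.2) vanishes. The same limit at a Lebesgue point of $S$ gives $S(\zeta,\xi,\zeta+\xi)=0$, and by homogeneity $S(\zeta,\xi,\zeta)=0$. No symmetry has been used so far, so permuting the arguments also gives $S(\zeta,\zeta,\xi)=0$.

By the symmetry of $S$, the last identity means that $S(q,q',q'')=(q\cdot q')(c\cdot q'')$ for some vector $c$. The preceding identity becomes $(\zeta\cdot\xi)(c\cdot\zeta)=0$, so $c=0$. Hence $S=0$ near $y_0$, a contradiction. $\square$

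*Identification of $P_k$.* Suppose that the terms of degree less than $k$ agree. Lemma 2.1 and polarization give

$$\int_\Omega(P_k^{(1)}-P_k^{(2)})(x;\nabla w_1,\dots,\nabla w_k)\cdot\nabla v=0$$

for all solutions with data in $C_c^2(\Gamma)$. Fix $w_3,\dots,w_k$ and apply Theorem 1.2. Then let their gradients run through local frames. This gives $P_k^{(1)}=P_k^{(2)}$, and Theorem 1.1 follows by induction. $\square$

## 4 Proof of Theorem 1.3

A constant is called *universal* if it depends only on $n$. Other constants may depend on $\gamma_1,\gamma_2,A$.

### 4.1 Smoothing and scalar estimates

For $\gamma=e^{2\sigma}$ put

$$\epsilon(\gamma)=\limsup_{|x-x'|\to0}\frac{|\sigma(x)-\sigma(x')|}{|x-x'|^{1/2}}.$$

This number tends to zero when space is magnified. It does not increase when $\gamma$ is multiplied by a smooth positive function, or $\sigma$ by a smooth cutoff.

Let $\sigma(x,\ell)=\theta_\ell*\sigma(x)$, with $\theta$ an even mollifier. For $\epsilon(\gamma)<\epsilon<1$, small $\ell$ and $|k|\ge1$,

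$$|\sigma(x)-\sigma(x,\ell)|+\ell^{|k|}|\partial^k_{x,\ell}\sigma(x,\ell)|\le C_k\epsilon\ell^{1/2}.\tag{4.1}$$

If $\sigma=\sigma^\sharp+\sigma^\flat$ with $\sigma^\sharp$ smooth, then $L=\nabla\cdot\gamma\nabla$ satisfies

$$e^{-\sigma^\sharp}Le^{-\sigma^\sharp}=(\nabla+\nabla\sigma^\sharp)\cdot e^{2\sigma^\flat}(\nabla-\nabla\sigma^\sharp)=:\Delta+\mathsf e.\tag{4.2}$$

We use this with $\sigma^\sharp=\sigma(x,\ell)$, either in the variable $x$ or in $z=(x-y)/r$. Suppose that $\ell$ corresponds to the length $1/k$ in the working variable, where $k\ge1$ has bounded first and second derivatives. Then (4.1) gives

$$\mathsf eU=g_0+\nabla\cdot g_1,\qquad k^{-1}|g_0|+|g_1|\le C\epsilon\ell^{1/2}(k|U|+|\nabla U|).\tag{4.3}$$

The next two lemmas are proved in the Appendix.

**Lemma 4.1** *Let $\varphi$ be smooth near a compact set $K$. Suppose that on $K$ we have $\nabla\varphi\ne0$, and that $\varphi''$ has positive trace on every two-plane containing $\nabla\varphi$. Let $\epsilon(\gamma)$ be small, depending only on $\varphi$ and $K$. If $v\in H^1$, $Lv=g_0+\nabla\cdot g_1$, and all three functions are supported in $K$, then for large $\tau$*

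$$\tau\|e^{\tau\varphi}v\|+\|e^{\tau\varphi}\nabla v\|\le C\tau^{-1/2}\|e^{\tau\varphi}g_0\|+C\tau^{1/2}\|e^{\tau\varphi}g_1\|.$$

Taking $\varphi=1/|x|$, cutting off and optimizing in $\tau$ gives the three-ball inequality. If $Lv=\nabla\cdot g$ in $B_{R_2}$ and $R_1<R<R_2$, then

$$\|v\|_{H^1(B_R)}\le CE_1^\vartheta E_2^{1-\vartheta},\qquad E_i=\|v\|_{L^2(B_{R_i})}+\|g\|_{L^2(B_{R_2})}.\tag{4.4}$$

For small $\epsilon(\gamma)$, the exponent $\vartheta\in(0,1)$ depends only on the radii, and it tends to $1$ as $R\downarrow R_1$.

**Lemma 4.2** *Let $\gamma=1$ outside $B_4$ and $|y|\le2$. Let $\Phi\in C^\infty(\mathbf R^n)$ satisfy $cI\le\Phi''\le I$, $|\nabla^3\Phi|\le1$, $|\Delta^2\Phi|\le c^2$ and $|\nabla\Phi(0)|\le4/r$, where $c>0$. If $\epsilon(\gamma)$ is small depending on $n,c$, and $r$ is small, then*

$$\nabla_z\cdot\gamma(y+rz)\nabla_zw=g_0+\nabla_z\cdot g_1$$

*has a solution in $\mathbf R^n$ with*

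$$[w]_\Phi:=\|e^{-\Phi}w\|+\|e^{-\Phi}\langle\nabla\Phi\rangle^{-1}\nabla w\|\le C\|e^{-\Phi}\langle\nabla\Phi\rangle^{-1}g_0\|+C\|e^{-\Phi}g_1\|.$$

### 4.2 A first localization

After a translation and a magnification, we may assume that $y_0=0$, $B_{20}\subset\widetilde\Omega$, and $B(10e,10)\subset D$ for a unit vector $e$. We may also assume that the numbers $\epsilon(\gamma_j)$ are below any prescribed universal bound. Put $D_1=B(e,1)$.

We claim that there is a universal $c_0>0$ with the following property. For every $u\in H^1(B_6)$ such that $L_1u$ has compact support in $D_1$, there is a unique $v\in H^1(V_0)$, where $V_0=B(e,1+c_0)$, with

$$L_2v=\nabla\cdot(A\nabla u)\ \text{ in }V_0,\qquad v=0\ \text{ in }D_1.\tag{4.5}$$

Uniqueness follows from unique continuation. If $u=G_1g$ with $g$ compactly supported in $D$, then $v=G_2\nabla\cdot(A\nabla u)$ works, by (1.5). Subtracting such a function, we may assume $L_1u=0$.

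We now use the quantitative Runge argument of [15]. Let $h\in L^2(B_4)$ and $D'=B(10e,1)$. Green's formula and a chain of inequalities (4.4) give

$$\Big|\int uh\Big|\le C\|G_1h\|_{H^1(B_6\setminus B_5)}\le Ce^{-k}\|h\|+Ce^{c_1k}\|G_1h\|_{L^2(D')}$$

for all $k\ge1$, with $c_1$ universal. By the Hahn–Banach theorem there are $g_k\in L^2(D')$ with

$$\|g_k\|\le Ce^{c_1k},\qquad \|u-G_1g_k\|_{L^2(B_4)}\le Ce^{-k}.$$

Let $v_k=G_2\nabla\cdot(A\nabla G_1g_k)$. The difference $v_{k+1}-v_k$ vanishes in $D_1$ and has norm $O(e^{c_1k})$. Its source is $O(e^{-k})$ in $B(e,2)$. By (4.4) with $\vartheta$ close to $1$, the sequence $v_k$ converges in $H^1(V_0)$. This proves the claim.

Next apply the inversion $x\mapsto\delta(x-\delta e)/|x-\delta e|^2$, followed by a rotation taking the image of $0$ to $e_n$. The universal number $\delta$ is chosen in Lemma 4.3. A conformal map preserves the form of (4.5) and (1.6), and scalar coefficients remain scalar. The complement of $V_0$ is mapped into $\overline{B_{\delta'}}$, where $\delta'=\delta/c_0$. We keep the same letters for the new coefficients, and cut off $\sigma_j$ in $\{|x|<\delta/8\}$ and $\{|x|>3\}$. Thus $\gamma_j$ is defined on $\mathbf R^n$ and equals $1$ outside $B_4$.

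Let $\mathcal S$ be the Hilbert space of solutions of $L_1u=0$ in $L^2(B_3)$. Cutting $u$ off in $2<|x|<5/2$ and using (4.5), we obtain a linear operator $\mathcal B$ on $\mathcal S$ with

$$L_2\mathcal Bu=\nabla\cdot(A\nabla u)\ \text{ for }|x|>\delta',\qquad \mathcal Bu=0\ \text{ for }|x|>1,\qquad\mathcal B1=0.\tag{4.6}$$

Also $A=0$ for $|x|>1$. By the closed graph theorem, $\mathcal B$ is bounded into $H^1(|x|>\delta')$. By elliptic regularity, $\mathcal Bu$ is continuous. Define

$$\|u\|_{y,r}^2=\int_{\mathbf R^n}|u|^2e^{-|x-y|^2/2r^2}dx,\qquad M(y,r)=\sup\{|\mathcal Bu(y)|:L_1u=0\text{ in }\mathbf R^n,\ \|u\|_{y,r}\le1\}.$$

The function $M$ decreases in $r$. Our aim is a sharp enough bound for it as $r\to0$. We begin with a crude one.

**Lemma 4.3** *Given $0<\eta<1/10$, if $\delta$ and then $\epsilon(\gamma_j)$ are small depending on $n,\eta$, we have*

$$M(y,r)\le C\exp(c_2\eta/r^2)\qquad(1/2\le|y|\le1),$$

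*with $c_2$ universal.*

*Proof.* We first show, with $c_3$ universal, that for $|k|\le2$ and $\tau\ge1$

$$|\mathcal Bu(y)|\le Ce^{c_3\eta\tau}\|e^{-\tau k\cdot(x-y)}u\|_{L^2(B_3)}.\tag{4.7}$$

It suffices to treat a finite $\eta$-net of vectors $k$. Choose a unit vector $e'\perp k$ and put

$$\varphi_\pm=-(k\pm\eta e')\cdot x+\eta(\log|x|+|x|^2).$$

Their Hessians have positive trace on every two-plane. Critical points of $\varphi_\pm$ are positive multiples of $k\pm\eta e'$, so they lie where $\varphi_\pm<\varphi_\mp$.

Cut off $\mathcal Bu$ in $\delta'<|x|<2\delta'$. For each sign, also cut it off near the critical points and apply Lemma 4.1. When the two estimates are added, each absorbs the error of the other near its critical points, as in [2]. With $\varphi=\max\varphi_\pm$ we obtain

$$\|e^{\tau\varphi}\mathcal Bu\|_{L^2(|x|>2\delta')}\le C\|e^{\tau\varphi}\nabla u\|_{L^2(B_1)}+Ce^{\tau(1+\eta\log2\delta')}\|u\|_{L^2(B_3)}.$$

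Choose $\delta$ so that $\eta\log2\delta'\le-7$. The right side is then at most $C\tau e^{2\eta\tau}\|e^{-\tau k\cdot x}u\|_{L^2(B_3)}$. Local boundedness in $B(y,\eta)$ gives (4.7).

We now split a solution into pieces with nearly linear weights. Choose a smooth uniformly convex $\varphi_0$, with bounded derivatives of order at least two and $\varphi_0''\le I/2$, such that $\varphi_0=|x|^2/4$ near $0$ and $\varphi_0\le\eta$ on $B_6$. For $x_i\in\overline{B_3}$ set $k_i=(x_i-y)/2$. Regard

$$\Phi=\frac{|x-y|^2}{4r^2},\qquad \Phi_i=r^{-2}\Big(\frac{|x_i-y|^2}4+k_i\cdot(x-x_i)+\varphi_0(x-x_i)\Big)$$

as functions of $z=(x-y)/r$. Then $\Phi_i\le\Phi$, and $r^2\Phi_i\le k_i\cdot(x-y)+\eta$ on $B_3$. There is a finite partition of unity $\chi_i(x)$ on $\overline{B_3}$, independent of $y$ and $r$, such that $\Phi_i=\Phi$ near $\operatorname{supp}\chi_i$. Since $|\nabla_z(\Phi-\Phi_i)|^2\le C(\Phi-\Phi_i)$, we have $[\,\cdot\,]_\Phi\le C[\,\cdot\,]_{\Phi_i}$.

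Let $u\in\mathcal S$ have $[u]_\Phi\le1$, the norms now being taken over $x\in B_3$. As $\nabla_z\chi_i=O(r)$, Lemma 4.2 provides $w_i$ with $[w_i]_{\Phi_i}\le Cr$ such that $\chi_iu-w_i\in\mathcal S$. Write

$$u=\sum(\chi_iu-w_i)+\sum w_i.$$

By (4.7), the finite norm $M'$ of $u\mapsto\mathcal Bu(y)$ with respect to $[\,\cdot\,]_\Phi$ satisfies $M'\le Ce^{(c_3+1)\eta/r^2}+CrM'$. This and Caccioppoli's inequality prove the lemma for small $r$. Monotonicity gives the remaining $r$. $\square$

### 4.3 Representation by harmonic functions

Let $\mu$ be the standard Gaussian measure in $z$. Let $\mathcal H=\bigoplus_N\mathcal H_N$ be the space of harmonic functions in $L^2(\mu)$, graded by degree. Denote its orthogonal projection by $\Pi$ and its degree operator by $\mathcal N$, and put

$$\lambda=(2\mathcal N+n)^{1/2}.$$

Write $a_j=\partial_{z_j}$, $a_j^*=z_j-a_j$ and $X_j=\Pi a_j^*|_{\mathcal H}$. With $W_j=a_j(2\mathcal N+n-2)^{-1}$ we have $X_j=z_j-|z|^2W_j$. Direct differentiation gives, on $\mathcal H$,

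$$X\cdot X=0,\qquad a_j^*=X_j+(a^*\cdot a^*)W_j,\qquad [a_j,X_k]=\delta_{jk}-2X_jW_k.\tag{4.8}$$

For $h\in\mathcal H_N$, the radial density of $|h|^2d\mu$ is concentrated at $|z|=\lambda+O(1)$, with Gaussian tails. Hence

$$\|\langle z\rangle^ke^{q\langle z\rangle}h\|_{L^2(\mu)}\simeq\|\lambda^ke^{q\lambda}h\|,\qquad h\in\mathcal H.$$

Also $\Pi$ is bounded for these weights, since it has rank one in the radial variable for each spherical harmonic. Here $|q|\le1$, and $k$ lies in a fixed large bounded range. We write $Y=O(p(\lambda))$ if

$$\|\lambda^ke^{q\lambda}Yh\|\le C\|\lambda^ke^{q\lambda}p(\lambda)h\|$$

for these $k,q$, with $C$ universal.

For an entire solution $u$ of $L_1u=0$, put

$$U(z)=r^{n/2}e^{\sigma_1^\sharp}u(y+rz),\qquad\sigma_1^\sharp=\sigma_1(y+rz,\ell),\qquad\ell=r/\langle z\rangle.$$

Then $\|U\|_{L^2(\mu)}\simeq\|u\|_{y,r}$, and $(\Delta_z+\mathsf e)U=0$ by (4.2).

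Lemma 4.2 for the Laplacian applies to all the weights above, after $\langle z\rangle$ is replaced by $(R^2+|z|^2)^{1/2}$ with $R$ large. Let $\Delta_0^{-1}$ be the solution operator normalized by $\Pi\Delta_0^{-1}=0$. By (4.3), $\Delta_0^{-1}\mathsf e$ costs a factor $C\epsilon(r\langle z\rangle)^{1/2}$, and $r|z|\le7$ on the support of its coefficients. So for small $\epsilon$ the Neumann series for

$$J=(I+\Delta_0^{-1}\mathsf e)^{-1}|_{\mathcal H}$$

converges in all these norms. It is an isomorphism onto the solutions $U\in L^2(\mu)$, with inverse $\Pi$. Thus every $\Psi\in\mathcal S^*$ has a unique representative $\widehat\Psi\in\mathcal H$ with $\Psi(u)=\langle\widehat\Psi,U\rangle$.

We now let $r$ depend on $y$. Put $\phi(y)=\frac12|y+4e_n|^2-12$. Its maximum on $\overline{B_1}$ is $\phi(e_n)=1/2$. Let $T$ be an integer larger than a universal constant. Let $1\le t\le T$, $0\le\rho\le1/4$ and $e^s\ge C_1T^4$, where $C_1$ is large. Set

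$$\psi=s+t(\phi-\rho),\qquad r=e^{-\psi},\qquad\mathcal U=\{|y|<2,\ t(\phi-\rho)>-1\},$$

$$\nu=\frac{t\lambda^2}2,\qquad\tau=\nu+Kt^2,\qquad\kappa=\frac\lambda r,\qquad\lambda_*=T^{-3}e^s,\qquad\omega=1+\frac\lambda{\lambda_*}.$$

The universal constant $K$ is fixed in the Appendix. On $\mathcal U$ we have $|y|>1/2$, $r\le e^{1-s}$ and $\tau\le C\omega\kappa$. Finally put

$$\mathfrak d=\nabla_y-\nu\nabla\phi,\qquad\mathcal D_0=\mathfrak d+r^{-1}X.$$

Since $\mathfrak d$ commutes with $r^{-1}X$, we have $\mathcal D_0^2=\mathfrak d^2+2r^{-1}X\cdot\mathfrak d$.

**Lemma 4.4** *For $\mathcal S^*$-valued functions $\Psi$ on $\mathcal U$ we have $\widehat{\nabla\Psi}=\mathcal D\widehat\Psi$, where $\mathcal D=\mathcal D_0+\mathcal E(y)$ and*

$$\mathcal E=O(\epsilon\omega\kappa^{1/2}),\qquad\mathcal E=\operatorname{div}_yO(\epsilon\kappa^{-1/2})+O(\epsilon\omega\nu^{1/2}).\tag{4.9}$$

*Proof.* For fixed $u$ the chain rule gives

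$$\partial_{y_j}U=\big(r^{-1}a_j-\psi_j(z\cdot a+\tfrac n2)+c_j\big)U,\qquad c_j=\big(r^{-1}z_j\langle z\rangle^{-2}+O(t)\big)\ell\partial_\ell\sigma_1.$$

For smooth $\Psi$, differentiate $\Psi(u)=\langle\widehat\Psi,U\rangle$, taking $U=Jh$ at the given point, with $h$ a polynomial. To justify this, use difference quotients in directions along which $r$ decreases. These directions span $\mathbf R^n$, and the quotients converge in $L^2(\mu)$ because $e^{|z|}Jh\in L^2(\mu)$. Weak derivatives and weak divergences are then handled by mollifying $\Psi$.

Using (4.8) and $z\cdot a=a^*\cdot a+\Delta_z$, we obtain the asserted formula with

$$\mathcal E_j=-(\Pi\mathsf eJ)^*(r^{-1}W_j-\psi_j)+(\Pi c_jJ)^*.$$

By (4.3), $\Pi\mathsf eJ=O(\epsilon\lambda^2\kappa^{-1/2})$. This gives the first bound in (4.9).

For the second, the terms containing $\psi_j$ or $O(t)$ are $O(\epsilon\nu\kappa^{-1/2})$. Replacing $J$ by $I$ makes an error $O(\epsilon\lambda)$. So does replacing $\mathsf e$ by its linear part $-\Delta_z\sigma_1^\sharp+2\nabla_z\cdot\sigma_1^\flat\nabla_z$. All these errors are $O(\epsilon\omega\nu^{1/2})$.

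Each remaining term is a multiplication by $r^{-1}c(y+rz,\ell)$, composed with operators independent of $y$ of total size $O(\lambda)$. Here $c$ is one of

$$\sigma_1-\sigma_1(\cdot,\ell),\qquad\ell\partial_\ell\sigma_1,\qquad\ell^2\partial^2_{x,\ell}\sigma_1.$$

Each such $c$ equals $\ell\nabla_x\cdot Z$ with $|Z|+\ell|\nabla_{x,\ell}Z|\le C\epsilon\ell^{1/2}$. This follows from (4.1) and the identity $\partial_\ell\sigma_1=-\nabla\cdot((x\theta)_\ell*\sigma_1)$, in which $x\theta$ has mean zero. In the first case one integrates this identity from $0$ to $\ell$. Taking the total derivative in $y$ at fixed $z$, we get

$$r^{-1}c=\langle z\rangle^{-1}\big\{\operatorname{div}_y[Z(y+rz,\ell)]+O(\epsilon t\langle z\rangle^2\ell^{1/2})\big\}.$$

This proves the second bound. $\square$

### 4.4 The main inequality

For $\mathcal H$-valued functions supported in $\mathcal K=\{|y|\le1,\ \phi\ge\rho\}$, define

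$$\|F\|_+=\|\lambda\tau^{1/2}F\|+\|\lambda\kappa^{-1/2}\mathfrak dF\|,$$

$$\|g\|_-=\inf\big\{\|\lambda g_0\|+\|\lambda(\tau/\kappa)^{1/2}g_1\|:\ g=\kappa g_0+\mathfrak d\cdot g_1,\ \operatorname{supp}g_i\subset\mathcal K\big\}.$$

The following estimate is proved in the Appendix.

**Lemma 4.5** *If $F\in H^1$ is supported in $\mathcal K$ and has only components with $\lambda\le\lambda_*$, then $\|F\|_+\le C\|\mathcal D_0^2F\|_-$, with $C$ universal.*

We compare $\mathcal D_0^2$ with the true operator. Let $\sigma^\sharp=\sigma_2(y,\kappa^{-1})$, $\sigma^\flat=\sigma_2(y)-\sigma^\sharp$ and $\beta=\nabla_y\sigma^\sharp$. These operators are diagonal in the degree, with $\sigma^\flat=O(\epsilon\kappa^{-1/2})$ and $\beta=O(\epsilon\kappa^{1/2})$. With $Y=r^{-1}X+\mathcal E$ we have

$$\begin{aligned}\mathcal P:=e^{-\sigma^\sharp}\mathcal D\cdot\gamma_2\mathcal De^{-\sigma^\sharp}={}&\mathfrak d\cdot e^{2\sigma^\flat}\mathfrak d+\mathfrak d\cdot e^{\sigma^\flat}(Y-\beta)e^{\sigma^\flat}+e^{\sigma^\flat}(Y+\beta)e^{\sigma^\flat}\cdot\mathfrak d\\&+e^{\sigma^\flat}(Y+\beta)\cdot(Y-\beta)e^{\sigma^\flat}.\end{aligned}$$

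Since $X\cdot X=0$, the last term equals

$$r^{-1}(X\cdot\mathcal E+\mathcal E\cdot X+\beta\cdot X-X\cdot\beta)+O(\epsilon\omega^2\kappa).$$

Now $\beta\cdot X-X\cdot\beta=\operatorname{div}_y[X,\sigma^\flat]$. By (4.9), the last term is therefore $r^{-1}\operatorname{div}_y\Sigma+O(\epsilon\omega^2\kappa\nu^{1/2})$, where $\Sigma=O(\epsilon\lambda\kappa^{-1/2})$. Moreover

$$r^{-1}\operatorname{div}_y\Sigma=\mathfrak d\cdot r^{-1}\Sigma-r^{-1}\Sigma\cdot\mathfrak d+O(\epsilon\nu\kappa^{1/2}).$$

Altogether,

$$\mathcal P-\mathcal D_0^2=\mathfrak d\cdot O(\epsilon\kappa^{-1/2})\mathfrak d+\mathfrak d\cdot O(\epsilon\omega\kappa^{1/2})+O(\epsilon\omega\kappa^{1/2})\cdot\mathfrak d+O(\epsilon\omega^2\kappa\nu^{1/2}).$$

Consequently, with $C$ universal,

$$\|(\mathcal P-\mathcal D_0^2)F\|_-\le C\epsilon\|\omega^3F\|_+.\tag{4.10}$$

Let $f(y)$ represent the functional $u\mapsto\mathcal Bu(y)$, and let $f^A(y)$ represent $u\mapsto A(y)\nabla u(y)$. The first functional belongs to $H^1(\mathcal U;\mathcal S^*)$, as one sees by summing Caccioppoli's inequality over an orthonormal basis of $\mathcal S$. By (4.6) and Lemma 4.4,

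$$\mathcal D\cdot(\gamma_2\mathcal Df-f^A)=0\ \text{ in }\mathcal U,\qquad f=f^A=0\ \text{ for }|y|>1.\tag{4.11}$$

We record three estimates.

First, $\|f(y)\|\simeq M(y,r)$. For $0<d\le1$, the inequality $e^{-d|z|^2/2}\le e^{1/(2d)-|z|}$ and the weighted bounds for $J$ give

$$\|e^\lambda f(y)\|\le Ce^{1/(2d)}M(y,re^{-d}).\tag{4.12}$$

Second, the function $e^{\sigma_1(y)-\sigma_1^\sharp}Jh$ solves the rescaled conductivity equation and differs from $h$ by $O(r^{1/2})\|e^{-\lambda}h\|$ in $L^2(B_2)$. The Schauder estimate gives the same bound for the difference of gradients at $0$. Since $\nabla h(0)=\langle z,h\rangle$,

$$\big\|e^\lambda\big(r^{n/2+1}f^A-\gamma_1^{-1/2}Az\big)\big\|\le Cr^{1/2}.\tag{4.13}$$

Third, $\mathcal D-\nabla_y=O(tr^{-1}\lambda^2)$. Let $\chi_1\ge0$ be Lipschitz and vanish for $\phi\le\rho$. Testing (4.11) with $\chi_1^2\lambda^{-4}e^{2\lambda}f$ gives

$$\|\chi_1\lambda^{-2}e^\lambda\nabla f\|\le C\|(|\nabla\chi_1|+tr^{-1}\chi_1)e^\lambda f\|+C\|\chi_1e^\lambda f^A\|.\tag{4.14}$$

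Define, for all real $s$ and $t\ge0$,

$$E_t(s)=\big\|M(y,e^{-s-t(\phi(y)-\rho)})\big\|_{L^2(\phi>\rho)}.$$

Put $p=1$ in general, and $p=1/2$ if $A$ is scalar.

**Lemma 4.6** *Suppose that $H\ge1$ and*

$$E_0(s)\le H\exp(T^{-8}e^{2s})\quad\text{for all }s.\tag{4.15}$$

*Then, for all $s$ and with $C$ independent of $T,\rho,H$,*

$$E_T(s)\le CT^C\big(H+e^{(n/2+p)T(1/2-\rho)}\big)\exp(60\,T^{-8}e^{2s}).\tag{4.16}$$

*Proof.* By monotonicity it suffices to consider $e^s\ge C_1T^4$. Let $1\le t\le T$. Let $\chi$ be a smooth function of $t(\phi-\rho)$ which is $0$ below $1/3$ and $1$ above $2/3$. Then $F=e^{\sigma^\sharp}\chi f$ satisfies

$$\mathcal PF=e^{-\sigma^\sharp}\big\{\mathcal D\cdot(\chi f^A)+\mathcal D\cdot(\gamma_2f\nabla\chi)+\nabla\chi\cdot(\gamma_2\mathcal Df-f^A)\big\}.$$

On the strip $0<t(\phi-\rho)<1$ we have $r\ge e^{-s-1}$. Use (4.12) with $d=1$, together with (4.13)–(4.15). The terms containing $\nabla\chi$ then have $\|\cdot\|_-$ norm at most $Ce^{Cs}H\exp(e^4T^{-8}e^{2s})$.

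The first term equals

$$\big(\mathfrak d+r^{-1}X+O(\omega\kappa^{1/2})\big)\cdot(e^{-\sigma^\sharp}\chi f^A).$$

In the norm $\|\cdot\|_-$, its first and third parts gain a factor $CTr^{1/2}$. If $A$ is scalar, so does the second, by (4.13) and $X\cdot z=0$. Hence its norm is at most $CT\max_{\mathcal K}r^{-n/2-p}$. Since $e^{Cs}\le C'T^{4C}\exp(T^{-8}e^{2s})$, we conclude that $\|\mathcal PF\|_-\le Q(s)$, where $Q(s)$ has the form of the right side of (4.16).

Split $F=F'+F''$ into its components with $\lambda\le\lambda_*$ and $\lambda>\lambda_*$. By (4.12) with $d=1/\lambda_*$, and by (4.14),

$$\|\omega^3F''\|_++\|\mathcal D_0^2F''\|_-\le e^{C(s+T)-\lambda_*/2}\big(E_t(s+1/\lambda_*)+1\big).$$

Apply Lemma 4.5 to $F'$ and use (4.10). For universally small $\epsilon$, the term $C\epsilon\|F'\|_+$ is absorbed. Add the contribution of the strip, where $\chi\ne1$. If $C_1$ is large, we obtain

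$$E_t(s)\le CQ(s)+e^{-\lambda_*/4}E_t(s+1/\lambda_*).\tag{4.17}$$

We show by induction on $t=1,\dots,T$ that $E_t\le2CQ$. The preceding step, or (4.15) when $t=1$, gives

$$E_t(s)\le E_{t-1}(s+\tfrac12)=O\big(\exp(170\,T^{-8}e^{2s})\big).$$

When $s$ increases by $1/\lambda_*$, this exponential and $Q$ grow by a factor at most $\exp(510\,T^{-2}\lambda_*)\le e^{\lambda_*/8}$. So when (4.17) is iterated, the remainder tends to zero and the other terms sum to at most $2CQ(s)$. $\square$

### 4.5 Completion of the proof

Fix a large universal integer $T_0$, and put

$$T_{k+1}=T_k^2,\qquad\rho_0=0,\qquad\rho_{k+1}=\rho_k+T_k^{-1/2}.$$

Then $\rho_k\le1/4$. Lemma 4.3, with $c_2\eta=T_0^{-8}$, gives (4.15) for $T_0,\rho_0$ and some $H_0$.

Suppose that (4.15) holds for $T_k,\rho_k,H_k$. On $\{\phi>\rho_{k+1}\}$, the radius in $E_{T_k}(s)$ is at most $e^{-s-\sqrt{T_k}}$. Since $60T_k^{-8}e^{-2\sqrt{T_k}}\le T_{k+1}^{-8}$, estimate (4.16) yields (4.15) for $T_{k+1},\rho_{k+1}$ with $H_{k+1}=e^{CT_k}H_k$. Thus (4.15) holds at every stage, and $H_k\le\exp(C\sqrt{T_k})$.

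Take $s=0$ in (4.16), and write $r_k(y)=e^{-T_k(\phi(y)-\rho_k)}$. On a ball $V$ about $e_n$ of small universal radius, $\phi$ is so close to $1/2$ that

$$\big\|r_k^{n/2+p+1/2}M(y,r_k)\big\|_{L^2(V)}\to0.$$

Along a subsequence the convergence holds at almost every $y\in V$.

Let $u$ be an entire solution of polynomial growth. If $\nabla u(y)=0$, the Schauder estimate gives $\|u-u(y)\|_{y,r}=O(r^{n/2+3/2})$. Hence $\mathcal Bu(y)=0$ at such a point $y$. For every $u$ we have $\|u-u(y)\|_{y,r}=O(r^{n/2+1})$, so $\mathcal Bu=0$ in $V$ when $A$ is scalar.

Solutions of polynomial growth are dense, in $C^1_{\rm loc}(V)$, among the solutions in $V$. Indeed, by the Runge property it suffices to approximate a solution in $B_5$. It can be written as $h+w$, with $h$ harmonic in $B_5$, $w\in\dot H^1(\mathbf R^n)$ and $L_1w=-\nabla\cdot((\gamma_1-1)\nabla h)$. We then approximate $h$ by harmonic polynomials.

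Shrink $V$, independently of $A$, so that the gradients of $n$ such solutions $u_i$ form a frame. Define $b$ by $\mathcal Bu_i=b\cdot\nabla u_i$. It is continuous, and $\mathcal Bu=b\cdot\nabla u$ for every $u$ of polynomial growth. By density and Caccioppoli's inequality, (4.6) gives (1.6) for all solutions in $V$.

Finally undo the inversion. The field $b$ vanishes on an open part of $V\cap D$, hence on all of it by unique continuation. This proves Theorem 1.3. $\square$

## 5 Appendix: Proofs of Lemmas 4.1, 4.2 and 4.5

*Proof of Lemma 4.1.* For $\gamma=1$ this is Hörmander's Carleman estimate [9, Chapter 28], shifted by one derivative by conjugation with $(\tau^2-\Delta)^{-1/2}$. In general, apply it to $e^{\sigma(x,1/\tau)}v$. By (4.3) with $k=\tau$, the term $\mathsf e$ contributes at most $C\epsilon$ times the left side. $\square$

*Proof of Lemma 4.2.* For $v\in C_c^\infty$ and $U=e^\Phi v$, the commutator of the symmetric and antisymmetric parts of $e^\Phi\Delta e^{-\Phi}$ gives

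$$\|e^\Phi\Delta v\|^2\ge\int4\Phi''(\nabla U,\nabla U)+\big(4\Phi''(\nabla\Phi,\nabla\Phi)-\Delta^2\Phi\big)U^2.$$

Also $\|\nabla U\|^2+\|U\nabla\Phi\|^2\ge\int(\Delta\Phi)U^2\ge nc\|U\|^2$. Therefore

$$\|e^\Phi\nabla v\|+\|e^\Phi\langle\nabla\Phi\rangle v\|\le C\|e^\Phi\Delta v\|.$$

Duality and Caccioppoli's inequality prove the lemma for $\gamma=1$.

In general use (4.2) with $\ell=r/\langle\nabla\Phi\rangle$. On the support of the coefficients of $\mathsf e$ we have $r\langle\nabla\Phi\rangle\le C$. So by (4.3), $\mathsf e$ is a perturbation of norm at most $C\epsilon$, and a Neumann series applies. $\square$

*Proof of Lemma 4.5.* All constants here are universal. We may project the sources onto $\lambda\le2\lambda_*$, where $\tau\le C\kappa$. In Steps 1 and 2 we also allow $\nu$ to be replaced by $\nu-t/2$.

**Step 1.** We show that for $f\in H^2$, compactly supported in $\mathcal U$ and with $\lambda\le2\lambda_*$,

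$$t^{-1/2}\|\mathfrak df\|+t\|\lambda f\|\le C\|r\mathcal D_0^2f\|.\tag{5.1}$$

Note that $[\mathfrak d_j^*,\mathfrak d_k]=2\nu\delta_{jk}$ and $\|\mathfrak df\|\simeq\|\nabla f\|+\|\nu f\|$.

First let $f$ have degree $N$, and put $c_N=2/(2N+n-2)$. The commutation relation (4.8) and the identity $\|af\|^2=N\|f\|^2$ give

$$Q_N:=\|X\cdot\mathfrak df\|^2-\|a\cdot\mathfrak d^*f\|^2=2\nu N\|f\|^2+\|\mathfrak df\|^2-c_N\|a\cdot\mathfrak df\|^2.$$

We bound the last term in two ways. On the one hand,

$$\|a\cdot\mathfrak df\|^2=\sum_{j,k}\langle\mathfrak d_k^*a_jf,\mathfrak d_j^*a_kf\rangle+2\nu N\|f\|^2\le N\|\mathfrak df\|^2.$$

Hence

$$Q_N\ge2\nu N\|f\|^2+\frac{n-2}{2N+n-2}\|\mathfrak df\|^2.$$

On the other hand, let $m_N$ be the squared norm of $a_1$ on $\mathcal H_N$. By (4.8), $m_1=1$ and $m_{N+1}\le1+(1-c_N)m_N$. Induction gives $c_Nm_N\le2/3$. By rotation invariance and Plancherel's theorem in $y$, we get $c_N\|a\cdot\nabla f\|^2\le\frac23\|\nabla f\|^2$. Hence

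$$Q_N\ge\tfrac14\|\nabla f\|^2-C\nu^2\|f\|^2.$$

As $\nu\simeq t(N+1)$, the two bounds together give

$$t^{-1}\|\mathfrak df\|^2+t^2\|\lambda f\|^2\le CQ_N.\tag{5.2}$$

For $f=\sum f_N$, subtract $\|(r\mathfrak d^{*2}+2a\cdot\mathfrak d^*)f\|^2$ from $\|r\mathcal D_0^2f\|^2$. This yields

$$\|r\mathcal D_0^2f\|^2\ge4\sum Q_N+\|r\mathfrak d^2f\|^2-\|r\mathfrak d^{*2}f\|^2+4\sum I_N,$$

$$I_N=\langle r\mathfrak d^2f_{N+1},X\cdot\mathfrak df_N\rangle-\langle a\cdot\mathfrak d^*f_{N+1},r\mathfrak d^{*2}f_N\rangle.$$

The difference of squares equals

$$-4\big\langle r^2(\Delta+\nu^2|\nabla\phi|^2)f,\ \nu(2\nabla\phi\cdot\nabla+n)f\big\rangle.$$

After integration by parts it is bounded by $Cte^{-2s}\|\nu^{1/2}\mathfrak df\|^2$.

In $I_N$ put $q=r\,af_{N+1}$, which has degree $N$. Then

$$I_N=\sum_j\langle[\mathfrak d_j^*,\mathfrak d^2]q_j,f_N\rangle+2\langle\nabla\psi\cdot q,\mathfrak d^{*2}f_N\rangle=4\langle\mathfrak d\cdot q,\nu f_N\rangle+2\langle\mathfrak d(\nabla\psi\cdot q),\mathfrak d^*f_N\rangle.$$

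So $|I_N|\le Cte^{-s}\lambda_*\|\mathfrak df_N\|\|\mathfrak df_{N+1}\|$. Since $e^{-s}\lambda_*=T^{-3}$, all the errors together are at most $CT^{-2}\|\mathfrak df\|^2$. They are absorbed by (5.2), which proves (5.1).

**Step 2.** Let $\mathcal D_0^2F=\kappa g_0+\mathfrak d\cdot g_1$. In each degree solve $(-\Delta+\kappa^2)w=\nabla\cdot g_1$ with $w\in H_0^1(\mathcal U)$. Then $\|\nabla w\|+\|\kappa w\|\le C\|g_1\|$.

Choose $\chi_0\in C_c^\infty(\mathcal U)$, equal to $1$ near $\mathcal K$, with $|\nabla^j\chi_0|\le Ct^j$. Then $F+\chi_0w\in H^2$, and

$$\|r\mathcal D_0^2(F+\chi_0w)\|\le C\|\lambda g_0\|+C\|\lambda g_1\|.$$

By (5.1),

$$t^{-1/2}\|\mathfrak dF\|\le C\|\lambda g_0\|+C\|\lambda g_1\|.\tag{5.3}$$

**Step 3.** Put $\varpi=(r^2t\tau)^{1/4}$. Conjugation by $r^{1/2}$ replaces $\nu$ by $\nu-t/2$. Conjugation by $\tau^{1/4}$ changes $X$ by a relative amount $O(t/\tau)$, and

$$\lambda t/\tau\le(Kt)^{-1/2}.\tag{5.4}$$

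So for large $K$ we may apply (5.3) to $\varpi F$ and absorb the commutator. Since $\nu/\kappa\le C\varpi^2\le C'\tau/\kappa$, we obtain

$$\|\lambda\kappa^{-1/2}\mathfrak dF\|\le C\|\lambda g_0\|+C\|\lambda(\tau/\kappa)^{1/2}g_1\|.\tag{5.5}$$

**Step 4.** Cut off the fundamental solution of $\Delta$ inside the unit ball, and let $k_1,\dots,k_n$ be its first derivatives. Then $k_0=\delta_0-\sum\partial_jk_j$ is smooth, where $\delta_0$ is the Dirac mass. In each degree define

$$\Theta_iF=e^{\nu\phi}\big(\tau^nk_i(\tau\,\cdot)*(e^{-\nu\phi}F)\big),\qquad0\le i\le n.$$

These operators commute with $\mathfrak d$, and $\Theta_iF$ is compactly supported in $\mathcal U$. Moreover

$$F=\Theta_0F+\tau^{-1}\sum_{j\ge1}\mathfrak d_j\Theta_jF.\tag{5.6}$$

By the Calderón–Zygmund theorem, $\Theta_i$ and $\tau^{-1}\mathfrak d\Theta_i$ are uniformly bounded on $L^2$, also after conjugation by $r$.

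Let $\Theta_i'$ be the difference between $\Theta_i$ and the same operator with $\tau+t$ in place of $\tau$. It satisfies the same bounds with an extra factor $t/\tau$, and

$$[\mathcal D_0^2,\Theta_i]=2r^{-1}X\cdot\mathfrak d\Theta_i'.$$

By (5.4) and (5.6),

$$\|r[\mathcal D_0^2,\Theta_i]F\|\le C(Kt)^{-1/2}\sum_{j\ge0}\|\mathfrak d\Theta_jF\|.$$

Apply (5.1) to each $\Theta_iF$, and fix $K$ large enough to absorb the commutators. We get

$$\sum_i\big(t^{-1/2}\|\mathfrak d\Theta_iF\|+t\|\lambda\Theta_iF\|\big)\le C\|\lambda g_0\|+C\|\lambda(\tau/\kappa)g_1\|.$$

By (5.6), the left side controls $\|\lambda\tau^{1/2}F\|$. Together with (5.5) and $\tau\le C\kappa$, this proves the lemma. $\square$
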